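# Sobolev and Dini regularity for the complex Monge–Ampère equation on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(\omega+i\partial\bar\partial\varphi)^n=e^F\omega^n$ on a compact Kähler manifold. We prove that $\varphi\in W^{2,1+\varepsilon}$ if $F$ is bounded, that $\varphi\in W^{2,p}$ for all $p<\infty$ if $F$ is continuous, and that $\varphi\in C^2$ if $F$ is Dini continuous. The first two statements are the complex counterparts of the theorems of De Philippis–Figalli–Savin, Schmidt and Caffarelli. Our exponent is explicit and independent of the dimension and the manifold. Its order is sharp for small $F$, and the Dini condition is sharp.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$. Let $F\in L^\infty(X)$ satisfy $\int e^F\omega^n=\int\omega^n$. By Yau [Y] and Kołodziej [K1, K2] there is a unique bounded $\omega$-plurisubharmonic solution of

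$$\omega_\varphi^n=e^F\omega^n,\qquad \omega_\varphi=\omega+i\partial\bar\partial\varphi,\qquad \sup_X\varphi=0.\tag{1}$$

For strictly convex solutions of the real equation $\det D^2u=e^F$, the interior regularity is well understood.

- Bounded $F$ gives $W^{2,1+\varepsilon}$ [DF, DFS, S].
- Continuous $F$ gives $W^{2,p}$ for every $p<\infty$ [C].
- Dini continuous $F$ gives $C^2$ (X.-J. Wang; see [JW]).
- Hölder continuous $F$ gives $C^{2,\alpha}$ [C].

These theorems rest on the geometry of convex sections, which plurisubharmonic functions lack. Purely local complex versions of the last three are false: the function $(1+|z_1|^2)|z'|^{2-2/n}$ has a smooth positive density and is not in $W^{2,n(n-1)}_{\rm loc}$ (see [BD]). More singular local solutions appear in [Sing]. The problem is whether the four statements hold for (1).

### Previous results

For bounded $F$, the solution is Hölder continuous [K3]. Chen and He [CH] bounded its Laplacian when $F\in W^{1,p}$ with $p>2n$. Chen and Cheng bounded its gradient when the modulus of continuity $m$ of $F$ satisfies $\int_0^1m(r)^2\,dr/r<\infty$ (see [LWZ, §2]).

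The Hölder case was settled recently by Li, Wang and Zheng [LWZ]: $F\in C^\alpha$ implies $\varphi\in C^{2,\alpha}$. For Hölder densities there are now also results on the Dirichlet problem [HZ], on local $C^{1,\beta}$ solutions [D+], and on Hessian equations on Hermitian manifolds [Herm].

The best Sobolev estimate I know that assumes no quantitative continuity is that of Cheng and Xu [CX]: $\varphi\in W^{2,p}$ if $|e^F-1|<\varepsilon(p,n,\omega)$. Because $\varepsilon$ depends on the background metric, this does not cover continuous $F$. To my knowledge the bounded, continuous and Dini cases were all open. For continuous $F$, even Lipschitz regularity was unknown.

### New results

For $K>0$ put

$$p(K)=1+\frac{e^{-K^2}}{3K}.$$

**Theorem 1.** *Suppose $\|F-F_0\|_{L^\infty}<K$ for some $F_0\in C^\infty(X)$. Then the solution of (1) satisfies*

$$\|\varphi\|_{W^{2,p(K)}(X)}\le C\big(X,\omega,K,\|F_0\|_{C^2}\big).$$

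The exponent does not depend on $n$, $X$, $\omega$ or $F_0$. It always exceeds $1$, and it tends to infinity as $K\to0$. Taking $F_0=0$, or taking $F_0$ to be a mollification of $F$, gives the following.

**Corollary 2.**

*(a) If $\|F\|_{L^\infty}<K$, then $\|\varphi\|_{W^{2,p(K)}}\le C(X,\omega,K)$.*

*(b) If $F$ is continuous, then $\varphi\in W^{2,p}(X)$ for all $p<\infty$, and hence $\varphi\in C^{1,\gamma}(X)$ for all $\gamma<1$. The norms are bounded in terms of $X$, $\omega$, the exponent, and the modulus of continuity of $F$.*

By a *modulus* we mean a continuous, concave, nondecreasing function $m$ on $[0,\infty)$ with $m(0)=0$. It is *Dini* if $\int_0^1m(r)\,dr/r<\infty$.

**Theorem 3.** *If $|F(x)-F(y)|\le m(d(x,y))$ for a Dini modulus $m$, then $\varphi\in C^2(X)$ and $C^{-1}\omega\le\omega_\varphi\le C\omega$, where $C=C(X,\omega,m)$.*

**Proposition 4 (sharpness).** *In each dimension $n\ge2$ there is a flat torus on which the following hold.*

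*(a) For all small $K$ there is $F$ with $\|F\|_{L^\infty}<K$ and $\varphi\notin W^{2,C/K}$, where $C$ is an absolute constant.*

*(b) For every modulus $m$ that is not Dini, there is $F$ with modulus of continuity $O(m)$ for which $\operatorname{tr}_\omega\omega_\varphi$ is unbounded.*

I do not claim that the decay of $p(K)-1$ for large $K$ is optimal.

### The idea

The method comes from Lee and Lee's work on the Gauss curvature flow with a shrinking obstacle [LL, §6]. Their flow contains a penalty term $\beta_\delta$ that is bounded but has uncontrolled derivatives. They multiply the largest radius of curvature by the bounded weight $e^{-\chi\beta_\delta}$. Convexity of the exponent produces a squared gradient in the metric of the linearized operator. Multiplied by the largest eigenvalue, this dominates the squared gradient in the background metric, which is the uncontrolled term.

We apply this device along a Monge–Ampère flow that starts at $\varphi$. The bounded quantity with uncontrolled derivatives is now the logarithmic density $f$, and the weight is $e^{Nf^2}$. The new step is to use the resulting dissipation *backward* in time. It bounds how much of the $L^p$ norm of the trace the flow can remove, and at time one the trace is bounded. For Theorem 3 we use another bounded weight with singular derivatives, which depends on the size of a holomorphic disc.

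Related exponential weights occur in [P] and [CC]. Integrating the second derivatives of the density by parts follows [CH]. Lemma 5 is due to Székelyhidi and Tosatti [ST], and auxiliary flows are used for Hölder densities in [LWZ, HZ]. The disc argument is a complex counterpart of the real three-point maximum principle of Hung, Liu and Trudinger [HLT].

## 2. Standard results used

Besides linear elliptic theory, we use the following.

**(A)** For smooth $F$, the solution of (1) is smooth and $\|\varphi\|_\infty\le C(X,\omega,\sup F)$ [Y]. If the normalized functions $F_j$ are uniformly bounded and converge to $F$ almost everywhere, then the corresponding solutions converge uniformly [K2].

**(B)** For smooth $F_0$, the flow $\partial_t\varphi=\log(\omega_\varphi^n/\omega^n)-F_0$, started at any smooth Kähler potential, has a smooth solution for all $t\ge0$ [Cao].

**(C)** (Aubin–Yau inequality [Y].) Let $\omega_\varphi^n=e^G\omega^n$ with $\varphi$ a smooth Kähler potential. Put $w=\operatorname{tr}_\omega\omega_\varphi$ and $q=\operatorname{tr}_{\omega_\varphi}\omega$. Then

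$$\Delta\log w\ge\frac{\Delta_0G}{w}-C(\omega)\,q,$$

where $\Delta=\operatorname{tr}_{\omega_\varphi}i\partial\bar\partial$ and $\Delta_0=\operatorname{tr}_\omega i\partial\bar\partial$. The scalar curvature term has been absorbed using $wq\ge1$.

**(D)** A viscosity solution of $\mathcal F(D^2u)=g$, with $\mathcal F$ concave and uniformly elliptic and $g$ Dini continuous, is $C^2$ in the interior [Kov].

## 3. Proof of Theorem 1

Mollify $F-F_0$ and add normalizing constants, which tend to zero. By (A) and weak compactness, it suffices to prove the estimate for smooth $F$ with $|F-F_0|\le K$.

Put $p=p(K)$. In this section, constants depend only on $X,\omega,K$ and $\|F_0\|_{C^2}$.

### 3.1. The flow

Run the flow (B) for $0\le t\le1$, starting from the solution of (1). We keep the letter $\varphi$ for the evolving potential. Put

$$f=\partial_t\varphi,\qquad dV=e^{F_0}\omega^n,\qquad\text{so that}\qquad \omega_\varphi^n=e^f\,dV.$$

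Differentiating in time gives

$$\partial_tf=\Delta f,\qquad \partial_tw=\Delta_0f.\tag{2}$$

Since $f(0)=F-F_0$, the maximum principle gives $|f|\le K$. Hence $|\varphi|\le C$. The product of the eigenvalues of $\omega_\varphi$ lies between two positive constants, so

$$C^{-1}\le w\le Cq^{n-1}.\tag{3}$$

Write $\langle\nabla a,\nabla b\rangle=\operatorname{Re}\,g_\varphi^{i\bar j}a_ib_{\bar j}$, and use the subscript $0$ for the same pairing with respect to $\omega$. Since $\omega_\varphi\le w\,\omega$,

$$|\nabla a|_0^2\le w\,|\nabla a|^2.\tag{4}$$

Since $\omega_\varphi$ is Kähler and $dV=e^{-f}\omega_\varphi^n$,

$$\int a\,\Delta b\,dV=-\int\langle\nabla a-a\nabla f,\nabla b\rangle\,dV.\tag{5}$$

Apply (C) with $G=f+F_0$. Together with (2) and $wq\ge1$, it gives $(\partial_t-\Delta)\log w\le Bq$ for a constant $B\ge0$. Also $(\partial_t-\Delta)\varphi=f-n+q$. Set

$$A=B+1,\qquad v=\log w-A\varphi.$$

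Then

$$(\partial_t-\Delta)v\le C,\qquad \partial_tv=\frac{\Delta_0f}{w}-Af.\tag{6}$$

**Lemma 5.** $w(\cdot,1)\le C$.

*Proof.* On $X\times[0,1]$, the function $Q=t\log w-A\varphi$ satisfies

$$(\partial_t-\Delta)Q\le\log w-q+C\le(n-1)\log q-q+C.$$

If $Q$ attains its maximum at a positive time, then $q\le C$ there. So $w\le C$ there, and $Q\le C$. At $t=0$ we also have $Q\le C$. Thus $Q\le C$ everywhere, and we take $t=1$. ∎

### 3.2. Two energies

Put $N=1+K^{-2}$ and $U=pv+Nf^2$. Define

$$I(t)=\int e^{pv}\,dV,\qquad J(t)=\int e^{U}\,dV,$$

$$\mathcal D(t)=\int e^U\Big(\tfrac12|\nabla U|^2+\tfrac32N|\nabla f|^2\Big)dV.$$

Then $I$ is comparable to $\|w\|_{L^p}^p$, and

$$I\le J\le e^{NK^2}I.\tag{7}$$

The first lemma says that the weighted energy dissipates.

**Lemma 6.** $J'\le-\mathcal D+CI$.

*Proof.* By (2), $(\partial_t-\Delta)f^2=-2|\nabla f|^2$. With (6) this gives

$$\partial_tU\le\Delta U-2N|\nabla f|^2+C.$$

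Multiply by $e^U$, integrate, and use (5):

$$J'\le\int e^U\big(-|\nabla U|^2+\langle\nabla f,\nabla U\rangle-2N|\nabla f|^2\big)dV+CJ.$$

Since $N\ge1$, we have $\langle\nabla f,\nabla U\rangle\le\frac12|\nabla U|^2+\frac N2|\nabla f|^2$. Now use (7). ∎

The second lemma says that the same dissipation controls the decrease of $I$, with a coefficient proportional to $p-1$.

**Lemma 7.** *For every $\varepsilon>0$,*

$$I'\ge-\Big(\frac{p-1}{\sqrt N}+\varepsilon\Big)\mathcal D-C_\varepsilon I.$$

*Proof.* By (6),

$$I'\ge p\int\frac{e^{pv}}{w}\,\Delta_0f\,dV-CI.$$

Since $1/w=e^{-v-A\varphi}$, we have

$$\frac{e^{pv}}w\,dV=e^{(p-1)v-A\varphi+F_0}\,\omega^n.$$

Integrate by parts in the Kähler metric $\omega$, and then apply (4):

$$\begin{aligned}
p\int\frac{e^{pv}}{w}\Delta_0f\,dV
&=-p\int\frac{e^{pv}}{w}\big\langle(p-1)\nabla v-A\nabla\varphi+\nabla F_0,\nabla f\big\rangle_0\,dV\\
&\ge-(p-1)\int p\,e^{pv}|\nabla v||\nabla f|\,dV-C\int e^{pv}\,\frac{1+|\nabla\varphi|_0}{\sqrt w}\,|\nabla f|\,dV.
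\end{aligned}\tag{8}$$

For the first term, use $p\nabla v=\nabla U-2Nf\nabla f$ and $2\sqrt N|f|\le1+Nf^2\le e^{Nf^2}$. These give

$$\begin{aligned}
p\,e^{pv}|\nabla v||\nabla f|&\le e^U\big(|\nabla U||\nabla f|+\sqrt N|\nabla f|^2\big)\\
&\le\frac{e^U}{\sqrt N}\Big(\tfrac12|\nabla U|^2+\tfrac32N|\nabla f|^2\Big).
\end{aligned}$$

So the first term on the last line of (8) is at least $-(p-1)N^{-1/2}\mathcal D$.

By Young's inequality, the second term is at least

$$-\varepsilon\mathcal D-C_\varepsilon\int w^{p-1}\big(1+|\nabla\varphi|_0^2\big)dV.$$

It remains to bound this integral by $CI$. All norms below refer to $\omega$. We have $p>1$, $|\varphi|\le C$, $\Delta_0\varphi=w-n$ and $w\ge C^{-1}$. The Calderón–Zygmund and Gagliardo–Nirenberg inequalities therefore give

$$\|\varphi\|_{W^{2,p}}\le C\|w\|_{L^p},\qquad \|\nabla\varphi\|_{L^{2p}}^2\le C\|\varphi\|_{L^\infty}\|\varphi\|_{W^{2,p}}\le C\|w\|_{L^p}.\tag{9}$$

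By Hölder's inequality,

$$\int w^{p-1}\big(1+|\nabla\varphi|_0^2\big)dV\le C\|w\|_{L^p}^{p-1}\big(1+\|\nabla\varphi\|_{L^{2p}}^2\big)\le CI.\qquad∎$$

### 3.3. Going backward in time

Since $\sqrt N>1/K$ and $NK^2=K^2+1$,

$$\frac{p-1}{\sqrt N}<\theta:=\frac{e^{-K^2}}3,\qquad \theta\,e^{NK^2}=\frac e3<1.$$

Let $E=I-\theta J$. By (7),

$$(1-e/3)\,I\le E\le I.$$

Apply Lemma 6, and Lemma 7 with $\varepsilon=\theta-(p-1)/\sqrt N$. The dissipation terms cancel:

$$E'\ge-\theta\mathcal D+\theta\mathcal D-CI\ge-CE.$$

Hence $E(0)\le e^CE(1)$. By Lemma 5,

$$I(0)\le CE(0)\le CE(1)\le CI(1)\le C.$$

The first inequality in (9), at $t=0$, proves Theorem 1. ∎

## 4. Proof of Theorem 3

We first assume that $F$ is smooth and bound $w=\operatorname{tr}_\omega\omega_\varphi$. Constants $C$ depend only on $X,\omega,m$. In particular they do not depend on the parameter $\chi$ introduced in Step 2.

Using a fixed finite atlas, choose a coordinate ball $B_3\subset\mathbb C^n$ centred at a maximum point of $w$. Write $\omega=i\partial\bar\partial\rho$ there, with uniform bounds on $\rho$. Put

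$$u=\rho+\varphi,\qquad H=(u_{i\bar j}),\qquad G=\log\det H.$$

Write $H[\xi]=\sum u_{i\bar j}\xi^i\bar\xi^j$. Let $\lambda$ be the largest eigenvalue of $H(0)$. Then $0<H\le C\lambda\,\mathrm{Id}$ on $B_3$, and it suffices to bound $\lambda$.

By Corollary 2,

$$\|u\|_{C^{1,\gamma}(B_3)}\le C,\qquad\gamma=1-1/n.$$

Also $|G|\le C$ and $|G(x)-G(y)|\le\mu(|x-y|)$, where

$$\mu(r)=C\Big(r+\int_0^1m(r\tau)\,d\tau\Big).$$

This $\mu$ is a Dini modulus, is $C^1$ on $(0,\infty)$, and satisfies $\mu(r)\ge r$.

### Step 1. Pointed discs

Let $|c|\le1$, $|\xi|=1$ and $0<r\le1$, and let $a$ lie in the unit disc $\mathbb D$. Put $x(\zeta)=c+r\zeta\xi$ and $z=x(a)$. Let $\nu_a$ be harmonic measure on $\partial\mathbb D$ at $a$. Define

$$T=\int u(x(\zeta))\,d\nu_a(\zeta)-u(z),$$

$$s=\int|x(\zeta)-z|^2\,d\nu_a(\zeta)=r^2(1-|a|^2),\qquad M=\frac Ts.$$

The quotient $M$ has three properties.

1. $0<M\le C\lambda$.
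2. $M$ extends smoothly to $r=0$ and to $|a|=1$. At $r=0$ it equals $H(c)[\xi]$. For $a=0$ it equals $H(c)[\xi]+O(r^2)$, where the implied constant may depend on $u$.
3. $M\le Cr^{-1/n}$.

Indeed, $T=r^2y(a)$, where $-y_{\zeta\bar\zeta}=H(x(\zeta))[\xi]$ in $\mathbb D$ and $y=0$ on $\partial\mathbb D$. Comparison with $1-|\zeta|^2$ gives property 1. Property 2 holds because $y$ is smooth up to the boundary, jointly in all parameters, and $y(0)$ is even in $r$.

For property 3, subtract from $u(x(\zeta))$ its affine Taylor polynomial at $\zeta=0$. This does not change $T$. The remainder has $C^{1,\gamma}(\overline{\mathbb D})$ norm at most $Cr^{1+\gamma}$, and so does the harmonic extension of its boundary values. Their difference vanishes on $\partial\mathbb D$, so $T\le Cr^{1+\gamma}(1-|a|)$.

### Step 2. The weighted maximum

For a constant $\chi\ge1$ to be chosen, set

$$\kappa(s)=\chi\,\mu(\sqrt s),\qquad\beta(s)=\int_0^s\kappa(\sigma)\frac{d\sigma}\sigma.$$

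The Dini condition makes $\beta$ finite, and $\beta(s)\ge\sqrt s$. Choose $r_0=r_0(\chi,\mu)\in(0,1]$ so that $\kappa\le\frac12$ and $\beta\le1$ on $[0,r_0^2]$. Maximize

$$W=M\,e^{\beta(s)-L|c|^2}$$

over the compact set $|c|\le1$, $|\xi|=1$, $0\le r\le r_0$, $|a|\le1$.

Taking $c=0$ and $r=0$ shows that the maximum $W_0$ is at least $\lambda$. So at a maximum point

$$M\ge\lambda/e.\tag{10}$$

By property 1 we can fix $L$, independently of $\chi$, so large that $|c|<1$ at a maximum point.

The maximum does not occur at $r=0$. Passing to $a=0$ and small $r>0$ would change $M$ by $O(r^2)$ and raise $\beta$ by at least $r$.

It does not occur at $r>0$, $|a|=1$ either. Moving $a$ inward by $\varepsilon$ would change $M$ by $O(\varepsilon)$ and raise $\beta$ by at least $r\sqrt\varepsilon$.

If it occurs at $r=r_0$, then (10) and property 3 give $\lambda\le Cr_0^{-1/n}$, which is the desired bound. It remains to exclude, for large $\chi$, a maximum with $|c|<1$, $0<r<r_0$ and $|a|<1$.

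### Step 3. Three variations

At such a point, fix $c$ and put $\Phi(\sigma)=W_0e^{L|c|^2}\sigma e^{-\beta(\sigma)}$. Then $T-\Phi(s)$ has a local maximum, equal to zero, in the remaining variables. At that point

$$-s\Phi''(s)=M\big(\kappa(1-\kappa)+s\kappa'\big)\ge\tfrac12M\kappa.$$

Write

$$\widehat H=\int H(x(\zeta))\,d\nu_a,\qquad b=H(z)[\xi],\qquad \hat b=\widehat H[\xi],\qquad d=1-|a|^2.$$

*Moving the base point.* The Poisson integral is harmonic in $a$. Hence $\partial_a\partial_{\bar a}(T-\Phi(s))\le0$ reads

$$b\ge\Phi'-r^2|a|^2\Phi''.\tag{11}$$

*Dilating and rotating the disc.* Replace $r\xi$ by $\tau\xi$, with $\tau\in\mathbb C$ near $r$. Then $s=|\tau|^2d$, and $\partial_\tau\partial_{\bar\tau}(T-\Phi(s))\le0$ reads

$$\hat b-|a|^2b\le d\,\Phi'+r^2d^2\,\Phi''.\tag{12}$$

Subtract $d$ times (11) from (12). Since $d+|a|^2=1$,

$$\hat b-b\le s\,\Phi''\le-\tfrac12M\kappa.\tag{13}$$

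*Translating the disc.* Now vary only $c$. The function $T$ is touched from above by a constant multiple of $e^{L|c|^2}$. Comparing complex Hessians gives

$$P:=H(z)-\widehat H+(L+L^2)\,T\,\mathrm{Id}\ge0.\tag{14}$$

### Step 4. Using the equation

By (13) and (14), $\operatorname{tr}P\ge P[\xi]\ge M\kappa/2$. By (10), $H(z)\le CM\,\mathrm{Id}$. Therefore

$$\operatorname{tr}\big(H(z)^{-1}P\big)\ge\kappa(s)/C.\tag{15}$$

We now bound the same trace from above. Concavity of $\log\det$, followed by Jensen's inequality, gives

$$\operatorname{tr}\big(H(z)^{-1}(H(z)-\widehat H)\big)\le\int\big(G(z)-G(x(\zeta))\big)d\nu_a\le\mu(\sqrt s).$$

Since $\det H\ge C^{-1}$, we have $\operatorname{tr}H(z)^{-1}\le CM^{n-1}$. By property 3 and $\sqrt s\le r$,

$$T\operatorname{tr}H(z)^{-1}\le CsM^n\le Cs/r\le C\sqrt s\le C\mu(\sqrt s).$$

Inserting these two bounds in (15) gives $\chi\,\mu(\sqrt s)\le C\mu(\sqrt s)$. This is impossible once $\chi>C$.

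Thus $w\le C$. The lower bound on the determinant then gives $C^{-1}\omega\le\omega_\varphi\le C\omega$.

### Step 5. General $F$

Approximate $F$ uniformly by smooth normalized functions $F_j$ with common modulus $C(m(r)+r)$. By (A), the solutions converge uniformly to $\varphi$, and the two-sided bound passes to the limit.

As in [W], the local potentials $u_j$ solve one fixed concave, uniformly elliptic equation. Namely, $\mathcal F(D^2u_j)=e^{G_j/n}$, where

$$\mathcal F(D^2u)=\min\Big\{\tfrac1n\operatorname{tr}\big(Q\,(u_{i\bar j})\big):\ \det Q=1,\ C^{-1}\mathrm{Id}\le Q\le C\,\mathrm{Id}\Big\}.$$

The limit $u$ is a viscosity solution of $\mathcal F(D^2u)=e^{G/n}$. By (D), it is $C^2$. ∎

## 5. Proof of Proposition 4

The examples are complex versions of the anisotropic examples of X.-J. Wang [XW]. By taking products we may assume $n=2$. Let $X=\mathbb C^2/(4\mathbb Z[i])^2$ and $\omega=i\partial\bar\partial|z|^2$.

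Let $h$ be smooth and nonincreasing on $(-\infty,0]$, with $h(0)=0$. Assume that

$$\epsilon(\sigma):=|h'(\sigma)|+|h''(\sigma)|+|h'''(\sigma)|$$

is uniformly small. In particular $0\le h(\sigma)\le-\sigma$. Define $u=e^\sigma$ on $0<|z|\le1$ implicitly by

$$e^{h(\sigma)}|z_1|^2+e^{-h(\sigma)}|z_2|^2=e^\sigma,$$

and set $u(0)=0$. There is a unique such $\sigma$, because both functions $e^{\pm h(\sigma)-\sigma}$ decrease strictly from $\infty$ to $1$. The set $\{u<\tau\}$ is an ellipsoid whose volume is a fixed multiple of $\tau^2$.

Near the level set $\{\sigma=\sigma_0\}$, substitute

$$z_1=e^{(\sigma_0-h(\sigma_0))/2}y_1,\qquad z_2=e^{(\sigma_0+h(\sigma_0))/2}y_2,\qquad u=e^{\sigma_0}\tilde u.$$

This preserves the determinant of the complex Hessian. The function $\tilde u$ is defined by the same implicit equation, with $h(\sigma_0+\cdot)-h(\sigma_0)$ in place of $h$. By implicit differentiation, the 3-jet of $\tilde u-|y|^2$ on the unit sphere is $O(\epsilon(\sigma_0))$.

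It follows that $u$ is strictly plurisubharmonic away from $0$. With $G=\log\det(u_{i\bar j})$, we obtain

$$u_{1\bar1}\asymp e^{h(\sigma)},\qquad|\nabla u|\le C,\qquad|G|\le C\epsilon(\sigma),\qquad|\nabla G|\le C\epsilon(\sigma)/u.\tag{16}$$

Since $u$ is continuous, it is plurisubharmonic across $0$, and its Monge–Ampère measure has no atom there.

On $\frac12\le|z|\le1$ we have $\|u-|z|^2\|_{C^2}\le C\sup\epsilon$. Let $\eta$ be a cutoff supported in $B_1$ and equal to $1$ on $B_{1/2}$. Then $\varphi=\eta\,(u-|z|^2)$ solves (1), up to an additive constant. Its $F$ is smooth away from $0$, equals $G$ on $B_{1/2}$, and satisfies $|F|\le C\sup\epsilon$.

**(a)** Take $h(\sigma)=-\delta\sigma$. Then $\|F\|_{L^\infty}\le C\delta$ and $u_{1\bar1}\asymp u^{-\delta}$. By the volume formula, $u^{-\delta}\notin L^{2/\delta}$. Choose $\delta$ to be a small multiple of $K$.

**(b)** Fix a smooth probability density $\psi$ supported in $(0,1)$. For small $\delta>0$, take

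$$h'(\sigma)=-\delta\int m(e^{\sigma-\tau})\,\psi(\tau)\,d\tau.$$

Then $\epsilon(\sigma)\le C\delta\,m(e^\sigma)$. Since $m$ is not Dini, $h(\sigma)\to\infty$ as $\sigma\to-\infty$. So $u_{1\bar1}$ is unbounded.

It remains to check the modulus of $G$, extended by $G(0)=0$. Let $r=|x-y|$, and let $\ell\ge1$ be a Lipschitz constant for $u$. If $u(x)\le2\ell r$, then (16) gives $|G(x)|+|G(y)|\le Cm(r)$. Otherwise $u\ge r$ on the segment from $x$ to $y$. By concavity of $m$, on that segment

$$|\nabla G|\le Cm(u)/u\le Cm(r)/r.$$

In both cases $|G(x)-G(y)|\le Cm(r)$. ∎
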